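\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sS}{\mathsf{s}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pn}[1]{[\![#1]\!]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

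\begin{document}

\title[The kinetic limit of KP-I]{On the kinetic limit of weakly nonlinear random waves for the KP-I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the KP-I equation on the plane with Gaussian data in the kinetic scaling, with a small but fixed optical thickness. We prove that the energy density has a deterministic limit for all macroscopic times, and we express this limit through the triangular factorization of a free unitary Brownian motion. The limit agrees with the wave kinetic equation up to the first collision term, but not beyond. For suitable data the kinetic equation sends energy in directions in which the true dynamics sends none.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the statistics of small random solutions of the KP-I equation
\begin{equation}\label{KP}
\partial_tu+\partial_x^3u-3\partial_x^{-1}\partial_y^2u+3\partial_x(u^2)=0,\qquad (x,y)\in\R^2 .
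\end{equation}
In \cite{dST}, de Suzzoni and Tzvetkov expanded the covariances of the Fourier modes of periodic solutions of size $\varepsilon$, for $|t|\lesssim\varepsilon^{-1}$. At order $\varepsilon^2$ they found the collision operator of wave turbulence theory, whose natural time scale is $\varepsilon^{-2}$. Among their models, KP-I is the one with three wave resonances. Our aim is to find the statistics of \eqref{KP} at times of order $\varepsilon^{-2}$ and later, for wave packets on the plane.

We first describe the data. Write $k=(\xi,\eta)$ for the wave vector. Take finitely many real functions $\alpha_j,\beta_j\in C_c^\infty(\R)$, real even functions $m_j\in C_c^\infty(\{\xi\ne0\})$, and independent real white noises $W_j$ on $\R^2$. For $N\gg1$ and $\lambda>0$ set
\begin{equation}\label{data}
u|_{t=0}=\lambda w,\qquad w=N^{-1/2}\sum_j\beta_j(y/N)\,m_j(D_x,D_y)\big[\alpha_j(x/N)W_j\big].
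\end{equation}
Almost surely $w$ is a Schwartz function, and its $x$-frequencies lie in a fixed compact set $\cK\subset\R\setminus\{0\}$. Its spectrum near the point $N(X,Y)$ is $N^{-1}n_0$, where
$$
n_0(X,Y,k)=\sum_j\alpha_j(X)^2\beta_j(Y)^2m_j(k)^2 .
$$
The amplitude is $\varepsilon=\lambda N^{-1/2}$ and the kinetic time is $\varepsilon^{-2}=N/\lambda^2$. Thus $\lambda^2$ is the size of the packet measured in mean free paths. We keep $\lambda$ fixed, let $N\to\infty$, and study the energy density
$$
\mathcal E_N(\tau,X,Y)=N\,u^2(N\tau,NX,NY).
$$

The dispersion relation is $\omega(k)=-\xi^3-3\eta^2/\xi$. Wave turbulence theory predicts that $\mathcal E_N$ converges, for $\tau>0$, to $e^{\rm kin}_\lambda=(2\pi)^{-2}\int n\,dk$, where
\begin{equation}\label{WKE}
(\partial_\tau+\nabla\omega\cdot\nabla_{X,Y})n=\frac{9\xi}{\pi}\int\delta(\omega-\omega_1-\omega_2)\big(\xi n_1n_2-\xi_1nn_2-\xi_2nn_1\big)\,dk_1,\qquad n|_{\tau=0}=\lambda^2n_0 .
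\end{equation}
Here $k_2=k-k_1$, and the indices denote evaluation at $k_1$ and $k_2$. The prediction is meaningful for all times.

\begin{proposition}\label{prop:wke}
For small $\lambda$, equation \eqref{WKE} has a unique global solution in the class described in Section~\ref{sec:wke}. It is a power series in $\lambda^2$ which converges uniformly for $\tau\in[0,\infty]$.
\end{proposition}

The statement of our main result uses the notation
$$
\Box=3\partial_Y^2-\partial_X\partial_\tau,\qquad h(s)=\log(1+s)-s,\qquad \vartheta_p=X-2Yp+12\tau p^2 .
$$
We let $\Omega=\Omega(\tau,X,Y)\in L^\infty(\R^2)$ be the indicator function of $\{(\zeta,p):\zeta>\vartheta_p\}$. In Section~\ref{sec:limit} we construct from $n_0$ a von Neumann algebra $\cM\supset L^\infty(\R^2)$ with a trace $\tr$, and a unitary $\sS\in\cM$. This unitary is the endpoint of a free unitary Brownian motion with variance given by $\lambda^2n_0$. It factors as $\sS=\sk_+\sk_-^{-1}$, with $\sk_+$ lower triangular and $\sk_-$ upper triangular in the variable $p$. We set $\sff=\sk_+^*\sk_+-1$. This element does not depend on $(\tau,X,Y)$.

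\begin{theo}\label{th1}
For data of the form \eqref{data}, there is $\lambda_0>0$ such that the following holds for $0<\lambda\le\lambda_0$. With probability tending to one, \eqref{KP} has a unique solution $u\in C(\R;H^3(\R^2))$. For every $g\in C_c^\infty(\R^3)$, we have $\langle\mathcal E_N,g\rangle\to\langle e_\lambda,g\rangle$ in probability as $N\to\infty$, where
\begin{equation}\label{main}
e_\lambda=\frac1{3\pi}\,\Box\,\tr h(\Omega\,\sff\,\Omega).
\end{equation}
\end{theo}

Formula \eqref{main} describes the whole evolution on the kinetic scale, and time enters it only through $\Omega$. We next compare it with the prediction. For $T\ge1$ set $g_T(\tau,X,Y)=T^{-1}g(\tau/T,X/T,Y/T)$. As $T\to\infty$, testing against $g_T$ measures the energy radiated with velocities in the cone generated by the support of $g$.

\begin{theo}\label{th2}
{\rm(i)} For all data \eqref{data} and all $g\in C_c^\infty((0,\infty)\times\R^2)$, we have $\langle e_\lambda-e_\lambda^{\rm kin},g\rangle=O(\lambda^6)$ as $\lambda\to0$.

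{\rm(ii)} There are data \eqref{data}, a nonnegative $g\in C_c^\infty((0,\infty)\times\R^2)$, and $c,\lambda_1,T_0>0$ such that for $0<\lambda\le\lambda_1$,
$$
\lim_{T\to\infty}\langle e_\lambda,g_T\rangle=0,\qquad\text{while}\qquad\langle e^{\rm kin}_\lambda-e_\lambda,g_T\rangle\ge c\lambda^6\quad\text{for all }T\ge T_0 .
$$
\end{theo}

The terms of order $\lambda^2$ and $\lambda^4$ are free transport and the first collision term. Part (i) is therefore the counterpart, at kinetic times, of the expansion in \cite{dST}. Part (ii) shows that \eqref{WKE} is not the kinetic limit of KP-I. Since $T_0N=T_0\lambda^2\varepsilon^{-2}$, the failure occurs within an arbitrarily small fraction of the kinetic time. No change of the positive constant in front of the collision operator can repair it.

\begin{remark}
The example consists of three packets $k_1,k_2,k_3$. The wave $k_1+k_2+k_3$ can be produced as $(k_1+k_2)+k_3$ or as $k_1+(k_2+k_3)$. The dispersion law of KP-I is degenerate in the sense of Zakharov and Schulman \cite{ZS1,ZS2}, and in the example both chains are resonant at the same time. Equation \eqref{WKE} adds their intensities, whereas their amplitudes cancel. This is only an interpretation. The proof rests on an algebraic identity valid to all orders in $\lambda$.
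\end{remark}

\begin{remark}
We do not treat large $\lambda$ or the torus, and we obtain the limit of the energy density rather than that of the full Wigner transform. The restriction on $\lambda$ is not a classical small data condition, since $\|u(0)\|_{L^2}\sim\lambda N^{1/2}$. Global existence for the data \eqref{data} is known \cite{MST}, but we do not use that result.
\end{remark}

Let us place these results among earlier ones. For the cubic Schr\"odinger equation, the kinetic equation was derived for short times in \cite{BGHS}, at the kinetic time by Deng and Hani \cite{DH1}, and over its lifespan in \cite{DH2}. See \cite{VW} for the $\beta$-FPUT chain and \cite{DGH} for a random matrix model. For three wave interactions, Ampatzoglou, Collot and Germain \cite{ACG} treat inhomogeneous data up to a small power of the kinetic time, and \cite{Br} reaches subkinetic times on tori. The works \cite{ST,HRST} reach the kinetic time for a lattice equation with noise. For KP-I, the kinetic equation and its extra invariants go back to \cite{ZS1}. It is the basis of the statistical theory in \cite{Z} and of the recent study of thermalization \cite{KKNN}. We know of no published result reaching the kinetic time for \eqref{KP}.

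The proof uses no Feynman diagram expansion of $u$. We first write $u^2$ exactly as a linear differential operator applied to the logarithm of a regularized Fredholm determinant. The algebra behind this is the classical inverse scattering theory of KP-I \cite{Ma,FA,Zh}; see also \cite{DLP}. The usual smallness conditions fail for \eqref{data}, and we replace them by the assumption that the scattering operator is close to the identity in operator norm. We verify this assumption by viewing the Lax equation as a rough differential equation \cite{Ly} and applying the matrix concentration inequality of \cite{BBH}. Finally, the scattering operator behaves like a random matrix of size $N$. We identify its limit with the operator-valued semicircular systems of \cite{Sh}; free unitary Brownian motion was introduced in \cite{Bi}.

Section~\ref{sec:wke} proves Proposition~\ref{prop:wke}. Sections~\ref{sec:det} and \ref{sec:prob} contain the deterministic and the probabilistic estimates. Theorem~\ref{th1} is proved in Section~\ref{sec:limit}, and Theorem~\ref{th2} in Section~\ref{sec:exp}.

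\section{Proof of Proposition~\ref{prop:wke}}\label{sec:wke}

Following \cite{ZS1}, write $k=k(p,q)=(p-q,q^2-p^2)$. This is a bijection from $\{p\ne q\}$ onto $\{\xi\ne0\}$, and
$$
dk=2|p-q|\,dp\,dq,\qquad\omega=-4(p^3-q^3),\qquad\nabla\omega=(12pq,6(p+q)).
$$
We have $\omega-\omega_1-\omega_2=-3\xi_1\xi_2\xi^{-1}\big(\xi^2-(\eta_1/\xi_1-\eta_2/\xi_2)^2\big)$. So the resonant pairs are $\{k_1,k_2\}=\{k(p,r),k(r,q)\}$ with $r\in\R$. On each of the two branches, the measure in \eqref{WKE} is $dr/(6|\xi|)$.

To $z=(\zeta,p)\in\R^2$ attach the plane $\{\vartheta_p=\zeta\}$ of the space $(\tau,X,Y)$. The planes of $z$ and $z'=(\zeta',q)$ meet along a line $(X,Y)(\tau;z,z')$ with velocity $\nabla\omega(k(p,q))$. At time zero its ordinate is
$$
Y(z,z')=-\frac{\zeta-\zeta'}{2(p-q)} .
$$
This line meets the plane of $z''=(\zeta'',r)$ at the time $t_*=t_*(z,z',z'')$ for which $12t_*$ is the second divided difference of $\zeta,\zeta',\zeta''$ at the nodes $p,q,r$. Along the line,
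\begin{equation}\label{line}
\zeta''-\vartheta_r=12(r-p)(r-q)(t_*-\tau).
\end{equation}
Set
$$
\sigma(\tau;z,z')=\frac{n\big(\tau,(X,Y)(\tau;z,z'),k(p,q)\big)}{4\pi|p-q|},
$$
and define $\sigma_0(z,z')$ in the same way from $n_0$. The function $\sigma_0$ is smooth, symmetric and supported in $\mathcal Z\times\mathcal Z$ for some compact rectangle $\mathcal Z$. By \eqref{line}, $dz''=12|r-p||r-q|\,dt_*dr$. Integrating \eqref{WKE} along characteristics therefore gives
\begin{multline}\label{mild}
\sigma(\tau;z,z')=\lambda^2\sigma_0(z,z')+\int\one_{0<t_*<\tau}\Big[\sigma(z,z'')\sigma(z'',z')-\sgn\big((p-q)(p-r)\big)\sigma(z,z')\sigma(z',z'')\\
-\sgn\big((q-p)(q-r)\big)\sigma(z,z')\sigma(z,z'')\Big](t_*)\,dz'' .
\end{multline}
By a solution of \eqref{WKE} we mean a solution of \eqref{mild} which, on bounded time intervals, is bounded and compactly supported in $(z,z')$. Uniqueness follows from Gronwall's lemma.

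The integral in \eqref{mild} is a bounded quadratic map on bounded Borel functions on $[0,\infty]\times\mathcal Z^2$, with norm at most $3|\mathcal Z|$. For small $\lambda$, iteration gives a uniformly convergent series $\sigma=\sum_{j\ge1}\lambda^{2j}\sigma^{(j)}$ with $\sigma^{(1)}=\sigma_0$. This is the mechanism of \cite{IS} for a rare gas in vacuum. Proposition~\ref{prop:wke} is proved.

For later use we note that $dz\,dz'=dX\,dY\,dk$, so that
\begin{equation}\label{ekin}
e^{\rm kin}_\lambda=\frac2\pi\iint(p-q)^2\sigma(\tau;z,z')\,\delta(\zeta-\vartheta_p)\delta(\zeta'-\vartheta_q)\,dz\,dz' .
\end{equation}

\section{A deterministic formula for the energy density}\label{sec:det}

In this section $w$ is any real Schwartz function with $x$-frequencies in $\cK$. Operators act on $L^2(\R_x)$, $D=-i\partial_x$, and $\Sch_r$ is the Schatten class. Let $\Pi_\pm$ truncate the Fourier kernel $B(p,q)$ of an operator to $\pm(p-q)>0$.

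We use two facts from \cite{GK}. First, $\Pi_\pm$ are orthogonal projections in $\Sch_2$ and are bounded on $\Sch_r$ for $1<r<\infty$. Second, an operator $B\in\Sch_2$ whose kernel is triangular, in $x$ or in $p$, is quasinilpotent. In that case $(1+B)^{-1}-1$ is triangular of the same type and $\det_2(1+B)=1$.

Set $V(y)=e^{iyD^2}w(\cdot,y)e^{-iyD^2}$. For an interval $I$, the Fourier kernel of $\int_IV$ is $(2\pi)^{-1}\widehat{\one_Iw}(k(p,q))$. Hence
\begin{equation}\label{HS}
\Big\|\int_IV(y)\,dy\Big\|_{\Sch_2}^2=\frac1{8\pi^2}\int\frac{|\widehat{\one_Iw}(k)|^2}{|\xi|}\,dk .
\end{equation}
Let $U$ solve $U'=i\lambda VU$ with $U(-\infty)=1$. The scattering operator $S=S_\lambda=U(+\infty)$ is unitary. Applying \eqref{HS} to the innermost integral of the Dyson series, we see that $\lambda w\mapsto S-1\in\Sch_2$ is an entire function on $L^1_yL^\infty_x\cap L^2_y\dot H^{-1/2}_x$. Assume that
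\begin{equation}\label{H}
\|S_\mu-1\|<1\qquad\text{for all }\mu\in[0,\lambda].
\end{equation}
Then the equation
\begin{equation}\label{LU}
K_--1=-\Pi_-\big((S-1)K_-\big)
\end{equation}
has a unique solution in $1+\Sch_2$, and $K_+=SK_-$ belongs to $1+\Pi_+\Sch_2$. With $\theta(p)=xp-yp^2+4tp^3$, define
$$
F=K_-^*K_--1=K_+^*K_+-1,\qquad\Omega_{t,x,y}=e^{-i\theta(D)}\one_{(0,\infty)}e^{i\theta(D)},\qquad\Psi(t,x,y)=\Tr h(\Omega_{t,x,y}F\Omega_{t,x,y}).
$$
The operator $1+F$ is positive and invertible. Let $\cL=\partial_x\partial_t+\partial_x^4-3\partial_y^2$.

\begin{proposition}\label{prop:det}
Under \eqref{H}, equation \eqref{KP} has a unique solution $u\in C(\R;H^3)$ with $u(0)=\lambda w$. In the sense of distributions,
\begin{equation}\label{hirota}
\tfrac32u^2=-\cL\Psi .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: construction of $u$.} Let $\mathfrak A$ be the Fr\'echet space of kernels $B$ such that $\langle k(p,q)\rangle^mB(p,q)\in L^2$ for all $m$. Translating $w$ in $x$ or $y$ conjugates $S$, $K_\pm$ and $F$ by the groups generated by $D$ or $D^2$. These operators depend smoothly on $w$, so $F\in\mathfrak A$.

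For any self-adjoint $F\in\mathfrak A$ with $1+F>0$, define $\Psi$ as above and set
$$
u=-2\partial_x\rho+2\partial_x^2\Psi,\qquad\rho=\frac1{2\pi}\iint F(p,q)e^{i\theta(p)-i\theta(q)}\,dp\,dq .
$$
By Plancherel's theorem, $F\mapsto\partial_x\rho$ is continuous from $\mathfrak A$ to $C(\R;H^m)$ for all $m$, and $\cL\partial_x\rho=0$.

Suppose first that $F$ has finite rank and a Fourier kernel in $C_c^\infty$. Then
$$
\Delta=\det(1+\Omega_{t,x,y}F\Omega_{t,x,y})=\det\Big(\delta_{ij}+c_j\int_x^\infty\overline{f_i}f_j\Big),
$$
where the $f_j$ solve $\partial_yf=i\partial_x^2f$ and $\partial_tf=-4\partial_x^3f$. Such Gram determinants satisfy Hirota's equation $\cL\log\Delta+6(\partial_x^2\log\Delta)^2=0$; see \cite[Chapter~3]{Hi}. Its linearization at $F=0$ gives $\cL\Tr(\Omega_{t,x,y}F)=0$. We also have $\log\Delta=\Psi+\Tr(\Omega_{t,x,y}F)$ and $\partial_x\Tr(\Omega_{t,x,y}F)=-\rho$. Hence $u=2\partial_x^2\log\Delta$ and \eqref{hirota} holds.

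Still for such $F$, put $G=e^{i\theta(D)}Fe^{-i\theta(D)}$ and $P=\one_{(0,\infty)}$. Differentiating the determinant gives
$$
\partial_x\Psi=\big\langle PG\delta_0,(1+PGP)^{-1}PG\delta_0\big\rangle .
$$
Further derivatives in $x,y$ replace occurrences of $G$ by commutators with $D$ and $D^2$. The $L^6$ Strichartz estimate, applied to singular vectors, gives
$$
\big\|\,\|e^{i\theta(D)}Be^{-i\theta(D)}\delta_0\|_{L^2}\big\|_{L^6_{x,y}}\lesssim\|B\|_{\Sch_2}.
$$
Therefore $F\mapsto\partial_x\Psi(t)\in W^{m,3}(\R^2)$ is locally Lipschitz for a seminorm of $\mathfrak A$, uniformly in $t$. By density, every self-adjoint $F\in\mathfrak A$ with $1+F>0$ yields a function $u\in\bigcap_mC(\R;W^{m,4})$ satisfying \eqref{hirota}. Applying $\partial_x^2$, we get $\cL u+3\partial_x^2(u^2)=0$.

\emph{Step 2: the initial value.} The operator $K(y)=U(y)K_-$ satisfies $K^*K=1+F$ and
$$
K(y)=1+i\lambda\,\Pi_+\int_{-\infty}^yVK-i\lambda\,\Pi_-\int_y^\infty VK .
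$$
Let $\Lambda(y)=e^{-iyD^2}K(y)e^{iyD^2}-1$. We write kernels in the variables $c=(x+x')/2$ and $r=x-x'$, and claim that $\Lambda$ is supported in $r\ge0$.

The variable dual to $c$ is $\xi=p-q$, and the map $B\mapsto e^{-isD^2}Be^{isD^2}$ shifts $r$ by $2s\xi$. In both integrals above $s\xi\ge0$. Multiplication by $w$ preserves the support condition too. The claim follows by iteration when $\lambda$ is replaced by a small $\mu$. It extends to $\mu=\lambda$, because $\Lambda(y)$ is real analytic in $\mu\in[0,\lambda]$ by \eqref{H}.

Let $P_x=\one_{(x,\infty)}$ and $F(y)=e^{-iyD^2}Fe^{iyD^2}=\Lambda+\Lambda^*+\Lambda^*\Lambda$. Then $\Lambda P_x=P_x\Lambda P_x$, and the product formula for $\det_2$ gives
$$
\Psi(0,x,y)=\log{\det}_2(1+P_xF(y)P_x)=-\|\Lambda(y)P_x\|_{\Sch_2}^2 .
$$
So $\partial_x\Psi(0,\cdot,y)$ is the diagonal value of the kernel of the trace class operator $\Lambda^*\Lambda$. That kernel is continuous in $r$ with values in $L^1_c$. Next,
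$$
(\partial_y-2i\partial_c\partial_r)\Lambda=i\lambda w\,\delta(r)+i\lambda w\Lambda,\qquad(\partial_y-2i\partial_c\partial_r)F(y)=0 .
$$
Test these equations in $(c,y)$ and integrate in $r$. As $r\downarrow0$, we find $\partial_c\Lambda\to-\lambda w/2$ and $\partial_cF(y)\to\partial_x\rho(0)$ as distributions in $(c,y)$. For $r>0$ we have $F(y)=\Lambda+\Lambda^*\Lambda$. Hence $\partial_x\rho=-\lambda w/2+\partial_x^2\Psi$ at $t=0$, that is, $u(0)=\lambda w$.

\emph{Step 3: regularity and uniqueness.} We have $u^2\in C(\R;H^m)$ for all $m$. The function
$$
v=u-e^{-it\omega(D)}\lambda w+3\int_0^te^{-i(t-t')\omega(D)}\partial_x(u^2)\,dt'
$$
belongs to $C(\R;L^4)$ and satisfies $\cL v=0$ and $v(0)=0$. Testing against $e^{-it\omega(D)}\varphi$ with $\hat\varphi\in C_c^\infty(\{\xi\ne0\})$ gives $v=0$, since such $\varphi$ are dense in $L^{4/3}$. Thus $u\in C(\R;H^3)$ solves \eqref{KP}. Uniqueness follows from the $L^2$ energy estimate for the difference of two solutions.
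\end{proof}

\section{Probabilistic estimates}\label{sec:prob}

From now on $w$ is given by \eqref{data}. We use the normalized quantities
$$
\tr_N=\frac{2\pi}N\Tr,\qquad\|B\|_r=(\tr_N|B|^r)^{1/r},\qquad\tn B=\|B\|+\|B\|_2 .
$$
The norm $\tn{\cdot}$ is submultiplicative. Let $\Op(b)=b(x/N,D)$ be the left quantization, so that $\|\Op(b)\|_2=\|b\|_{L^2}$. For $b\in C_c^\infty$, the operators $\Op(b)$ are uniformly bounded, and $\Op$ preserves products and adjoints up to $o(1)$ in $\|\cdot\|_2$. For $b\in L^2$ and a real polynomial $\phi$, Egorov's theorem and density give
\begin{equation}\label{egorov}
\big\|e^{-iN\phi(D)}\Op(b)e^{iN\phi(D)}-\Op\big(b(\zeta-\phi'(p),p)\big)\big\|_2\to0 .
\end{equation}

Fix an integer $R$ such that all $\beta_j$ are supported in $[-R,R]$. Dyadic intervals are taken inside $[-R,R]$ and have length at most one. For an interval $I$, set
$$
A_I^{(n)}=\int_{y_1>\dots>y_n,\ y_i\in NI}V(y_1)\cdots V(y_n)\,dy,\qquad A_I=A_I^{(1)},
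$$
$$
\Gamma_Ib(z)=\int\one_I(Y(z,z'))\,\sigma_0(z,z')\,b(z')\,dz',
$$
$$
\gamma_I(\zeta,p)=\frac1{(2\pi)^2}\int_I\int_0^\infty\!\!\int n_0(\zeta+2Yp,Y,k)\,e^{is(\eta+p^2-(p-\xi)^2)}\,dk\,ds\,dY .
$$
The map $\Gamma_I$ sends smooth functions to $C_c^\infty(\R^2)$.

\begin{lemma}\label{lem:cov}
We have $\tn{\E A_I^{(2)}}\lesssim|I|$. For fixed $I,J$, and for $b\in C_c^\infty$ or $b=1$,
$$
\E A_I^{(2)}=\Op(\gamma_I)+o(1),\qquad\E\big[A_I\Op(b)A_J\big]=\Op(\Gamma_{I\cap J}b)+o(1)
$$
in $\|\cdot\|_2$. Moreover $\E\|A_I\|_2^2\to\int\Gamma_I1$ and $\re\gamma_I=\frac12\Gamma_I1$.
\end{lemma}

\begin{proof}
Put $\varrho=\langle x/N\rangle^{-2}\langle x-x'\rangle^{-2}\langle s\rangle^{-2}$. By \eqref{data},
$$
\E\,w(x,y)w(x',y-s)=\frac1{(2\pi)^2N}\int n_0(x/N,y/N,k)e^{i\xi(x-x')+i\eta s}\,dk+O(N^{-2}\varrho),
$$
and the main term is $O(N^{-1}\varrho)$. The map $B\mapsto\E[w(y)Bw(y-s)]$ multiplies the kernel of $B$ by this function. The kernel of $e^{-isD^2}$ has modulus $(4\pi|s|)^{-1/2}$. Hence
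$$
\big\|\E\,V(y)\Op(b)V(y-s)\big\|_2\lesssim N^{-1}(1+|s|^{-1/2})\langle s\rangle^{-2}.
$$
Writing $m_j(D)$ as a convolution and applying the Cauchy--Schwarz inequality in the $x$ variable of the noise, we also get $\|\E V(y)V(y-s)\|\lesssim N^{-1}\langle s\rangle^{-2}$. This proves the first bound.

For $y=NY$ and $s\neq0$, two applications of \eqref{egorov} show that $N\,\E[V(y)\Op(b)V(y-s)]$ is, up to $o(1)$, the quantization of
$$
(2\pi)^{-2}\int n_0(\zeta+2Yp,Y,k)\,b(\zeta+2Y\xi,p-\xi)\,e^{is(\eta+p^2-(p-\xi)^2)}\,dk .
$$
We integrate in $(Y,s)$ by dominated convergence. The integral over $s>0$ with $b=1$ gives $\gamma_I$. The integral over $s\in\R$ imposes $k=k(p,q)$ with $q=p-\xi$, and the change of variable $\zeta'=\zeta+2Y(p-q)$ gives $\Gamma_{I\cap J}b$. The last two claims follow from \eqref{HS} and from $A_I^2=A_I^{(2)}+A_I^{(2)*}$.
\end{proof}

\begin{proposition}\label{prop:rough}
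There is $C$ such that, with probability tending to one,
$$
\tn{A_I^{(n)}}\le C^n|I|^{3n/8}\qquad\text{for all }n\ge1\text{ and all dyadic }I .
$$
Moreover, every moment of $\tn{A_I}$ is bounded uniformly in $N$.
\end{proposition}

\begin{proof}
Let $L=\log N$ and $\pn B=(\E\tn B^L)^{1/L}$. The estimates below also hold with $2L$ in place of $L$. Let $M_n=\sup_I|I|^{-3n/8}\tn{A_I^{(n)}}$, the supremum being over dyadic $I$.

\emph{Step 1: Gaussian inequalities.} For a centered Gaussian operator $G\in\Sch_2$, put
$$
\kappa(G)^2=\max\big(\|\E G^*G\|,\|\E GG^*\|,\E\|G\|_2^2\big),\qquad v(G)^2=\sup_{\|B\|_{\Sch_2}\le1}\E|\Tr GB|^2 .
$$
The noncommutative Khintchine inequality in $\Sch_L$ \cite[\S9.8]{Pi} gives
\begin{equation}\label{nck}
\pn G\lesssim\sqrt L\,\kappa(G).
\end{equation}
If $G$ is a $d\times d$ matrix, then \cite[Corollary~2.2 and Lemma~2.5]{BBH} imply that $\|G\|\le2\kappa+C(\kappa v)^{1/2}(\log d)^{3/4}+Cvt$ with probability at least $1-e^{-t^2}$. Together with Gaussian concentration for $\|G\|_2$, this gives
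\begin{equation}\label{bbh}
\pn G\lesssim\kappa(G)+L^2v(G)\qquad\text{if }d\le N^C .
\end{equation}

By \eqref{data}, $\E|\langle w,\varphi\rangle|^2\lesssim N^{-1}\|\one_\cK(D_x)\varphi\|_{L^2}^2$. With \eqref{HS} this gives $v(A_I)\lesssim N^{-1/2}$. Let $G=\int_{NI}V(y)B(y)\,dy$ with $B$ deterministic. For vectors $f,f'$ we obtain
$$
\E|\langle f',Gf\rangle|^2\lesssim N^{-1}\int_{NI}\int_\cK\big|\big\langle e^{-iyD^2}f',e^{i\xi x}e^{-iyD^2}B(y)f\big\rangle\big|^2\,d\xi\,dy .
$$
Sum over $f$ or $f'$ in an orthonormal basis, and use \eqref{HS} for $\E\|A_I\|_2^2$. This yields
\begin{equation}\label{kappa}
\kappa(A_I)\lesssim|I|^{1/2},\qquad\kappa(G)\lesssim|I|^{1/2}\sup_y\tn{B(y)} .
\end{equation}

To apply \eqref{bbh} we need a reduction to finite dimension. The kernel $A_I(p,q)$ vanishes unless $p-q\in\cK$. In mean square it is $O(N^C\langle p\rangle^{-1})$, by an integration by parts in $y$, and its gradient is $O(N^C\langle p\rangle)$. Let $Q$ project onto step functions of $p$, on a grid whose extent and inverse mesh are suitable powers of $N$. Then $Q$ has rank at most $N^{C'}$, and $\E\|A_I-QA_IQ\|_{\Sch_2}^2\le N^{-10}$ for every $I$. The bounds on $\kappa$ and $v$ persist when $V$ is replaced by $QVQ$.

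\emph{Step 2: the first level.} Call $I$ long if $|I|\ge N^{-9/10}$, and short otherwise. For long $I$, \eqref{bbh} and \eqref{kappa} give $\pn{A_I}\lesssim|I|^{1/2}$.

By Gaussian moment bounds and Sobolev embedding, the $L$-th moment norms of $\|w\|_{L^\infty}$ and of $N^{-1/2}\sup_y\|w(y)\|_{L^2}$ are $O(N^{-0.49})$. For short $I$, the bound $\|A_I\|\le N|I|\|w\|_{L^\infty}$ and \eqref{HS} then give $\pn{A_I}\lesssim|I|^{2/5}$.

Since $2/5>3/8$, summing $L$-th powers over dyadic intervals gives $\E M_1^L\le C^L$. By chaining, $\tn{A_J}\lesssim M_1|J|^{3/8}$ for every interval $J$.

\emph{Step 3: the second level.} We claim that $\pn{A_I^{(2)}}\lesssim|I|^{31/40}$. For short $I$ this follows from $\tn{A_I^{(2)}}\lesssim N|I|\|w\|_{L^\infty}M_1|I|^{3/8}$.

Let $I$ be long. The mean is controlled by Lemma~\ref{lem:cov}. Let $V'$ be an independent copy of $V$, with corresponding constant $M_1'$. Jensen's inequality and the rotation $(V,V')\mapsto(V\pm V')/\sqrt2$ give
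\begin{equation}\label{dec}
\pn{A_I^{(2)}-\E A_I^{(2)}}\le2\Big[\!\Big[\int_{NI}V(y)B(y)\,dy\Big]\!\Big],\qquad B(y)=\int_{N\inf I}^yV' .
\end{equation}
Condition on $V'$, and divide $I$ into $\ell\approx N^{1/50}$ equal intervals $I_j$. Write $B=B_0+B_1$, where $B_0$ equals on $NI_j$ the value $B^j$ of $B$ at the left endpoint. Then $\tn{B_1}\lesssim M_1'(|I|/\ell)^{3/8}$. By \eqref{nck} and \eqref{kappa}, $B_1$ contributes $O(M_1'|I|^{7/8})$.

The contribution of $B_0$ is $G=\sum_jA_{I_j}B^j$. It satisfies
$$
\kappa(G)\lesssim M_1'|I|^{7/8},\qquad v(G)\lesssim\ell N^{-1/2}M_1'|I|^{3/8}.
$$
After $A_{I_j}$ is replaced by $QA_{I_j}Q$, it acts on a fixed space of polynomial dimension. Since $L^2\ell N^{-1/2}\lesssim|I|^{1/2}$, \eqref{bbh} bounds it by $CM_1'|I|^{7/8}$ as well. This proves the claim. As $31/40>3/4$, we get $\E M_2^L\le C^L$. Hence $M_1+M_2\le C'$ outside an event of probability $O(1/N)$.

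\emph{Step 4: higher levels.} For fixed $N$, each $M_n$ is finite. If $I_-$ and $I_+$ are the two halves of $I$, then $A_I^{(n)}=\sum_{j=0}^nA_{I_+}^{(j)}A_{I_-}^{(n-j)}$. Thus
$$
M_n\le2^{-3n/8}\Big(2M_n+\sum_{j=1}^{n-1}M_jM_{n-j}\Big).
$$
For $n\ge3$ we have $2^{1-3n/8}\le2^{-1/8}$, so $M_n\le C\sum_{j=1}^{n-1}M_jM_{n-j}$. Comparison with the Catalan numbers concludes the proof.
\end{proof}

\section{The limit of the scattering data}\label{sec:limit}

We now define the limiting objects. For points $z_i=(\zeta_i,p_i)$, write $\sigma_{ij}=\sigma_0(z_i,z_j)$ and $Y_{ij}=Y(z_i,z_j)$. Consider the Fock space
$$
\mathcal F=\bigoplus_{n\ge0}L^2\big((\R^2)^{n+1},\ \sigma_{01}\sigma_{12}\cdots\sigma_{n-1,n}\,dz_0\cdots dz_n\big).
$$
The algebra $\cB=L^\infty(\R^2)$ acts by multiplication in $z_0$. Let $\sa_I=\mathsf c_I+\mathsf c_I^*$, where
$$
(\mathsf c_I\varphi)(z_0,\dots,z_{n+1})=\one_I(Y_{01})\,\varphi(z_1,\dots,z_{n+1}).
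$$
The $\sa_I$ form a $\cB$-valued semicircular system \cite{Sh}, with $E_\cB(\sa_Ib\,\sa_J)=\Gamma_{I\cap J}b$. Here $E_\cB$ is the compression to the component $n=0$. Let $\cM$ be the von Neumann algebra generated by $\cB$ and the $\sa_I$. Since $\sigma_0$ is symmetric, $\tr=\int E_\cB$ is a faithful normal trace on $\cM$.

Applying elements of $\cM$ to the function $1$ embeds $L^2(\cM)$ isometrically in $\mathcal F$. We write $[\varphi]_n$ for an element with kernel $\varphi$ in the $n$-th component. Right multiplication by $\cB$ acts on the last variable $z_n$. Define $\Pi_\pm$ on $\mathcal F$ as multiplication by $\one(\pm(p_0-p_n)>0)$ for $n\ge1$, and as the Riesz projection $\one(\pm D_\zeta>0)$ for $n=0$.

Let $\cP$ be the algebra of polynomials without constant term in the $\sa_I$, with $I$ dyadic, and in the elements of $C_c^\infty(\R^2)$. By Kaplansky's theorem it is dense in $L^2(\cM)\cap L^8(\cM)$. For $P\in\cP$, let $P_N$ be obtained by replacing $\sa_I$ with $A_I$ and $b$ with $\Op(b)$.

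\begin{lemma}\label{lem:free}
For $P,P'\in\cP$, we have $\tr_N(P_NP_N')\to\tr(PP')$ in probability.
\end{lemma}

\begin{proof}
We first show, by induction on the number of factors $\sa_I$, that
\begin{equation}\label{mean}
\|\E P_N-\Op(E_\cB P)\|_2\to0 .
\end{equation}
Let $P$ be a word, and let $A_I$ be the first Gaussian factor of $P_N$. Gaussian integration by parts writes $\E P_N$ as a sum, over the later factors $A_J$, of terms $B_0\,\E[\Gamma^N(B_1)B_2]$. Here $\Gamma^N$ is the deterministic map $B\mapsto\E[A_IBA_J]$, and $B_0,B_1,B_2$ are the words before, between and after the two factors.

The covariance operator of $A_I$ on $\Sch_2$ has norm $O(N^{-1})$ and trace $O(N)$, so its Hilbert--Schmidt norm is $O(1)$. Expand $A_I=\sum g_\alpha a_\alpha$ and $A_J=\sum g_\alpha a'_\alpha$ in independent standard Gaussians. The squared Hilbert--Schmidt norm of $\Gamma^N$, as an operator on $\Sch_2$, is
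$$
\sum_{\alpha,\beta}\Tr(a_\alpha a_\beta)\Tr(a'_\alpha a'_\beta)=O(1).
$$
By the Gaussian Poincar\'e inequality, the covariance operator of $B_1$ has norm $O(N^{-1})$. Therefore $\E\|\Gamma^N(B_1-\E B_1)\|_{\Sch_2}^2=O(N^{-1})$, and we may replace the term by $B_0\,\Gamma^N(\E B_1)\,\E B_2$. By Lemma~\ref{lem:cov}, this is asymptotically the recursion that determines $E_\cB P$. So \eqref{mean} holds.

Take $\chi\in C_c^\infty$ equal to $1$ on a large rectangle. Lemma~\ref{lem:cov} gives $\E\|(1-\Op\chi)A_I\|_2^2\to0$. We may thus insert $\Op\chi$ in front of $P_N$, and \eqref{mean} gives $\E\tr_N(P_NP_N')\to\tr(PP')$. The variance is $O(N^{-2})$, again by the Poincar\'e inequality.
\end{proof}

In particular $\|P_N\|_r\to\|P\|_r$ for even $r$. For random $B_N\in\Sch_2$ and $\sfb\in L^2(\cM)$, we write $B_N\to\sfb$ if $\|B_N-P_N\|_2\to\|\sfb-P\|_2$ in probability for every $P\in\cP$. This notion is linear and respects adjoints. It is also closed under approximation: $B_N$ converges if, for each $\delta>0$, there is a convergent sequence $B_N'$ with $\limsup\mathbb P(\|B_N-B_N'\|_2>\delta)\le\delta$. Below, a bound on a random sequence is meant to hold with probability tending to one.

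\begin{lemma}\label{lem:rules}
Suppose that $B_N\to\sfb$.
\begin{itemize}
\item[(a)] Let $B_N$ be self-adjoint, and let $\phi\in C^2$ have bounded second derivative and $\phi(0)=\phi'(0)=0$. Then $\tr_N\phi(B_N)\to\tr\phi(\sfb)$.
\item[(b)] If $B_N'\to\sfb'$ and both sequences are bounded in $\|\cdot\|_8$, then $B_NB_N'\to\sfb\sfb'$.
\item[(c)] We have $\Omega_{N\tau,NX,NY}B_N\to\Omega(\tau,X,Y)\sfb$, and $\one_J(D)B_N\to\one_J(p)\sfb$ for every interval $J$.
\item[(d)] The space $L^2(\cM)$ is invariant under $\Pi_\pm$, and $\Pi_\pm B_N\to\Pi_\pm\sfb$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For any trace,
\begin{equation}\label{lip}
|\tr\phi(B)-\tr\phi(B')|\le\|\phi''\|_\infty(\|B\|_2+\|B'\|_2)\|B-B'\|_2 .
\end{equation}
This reduces the claim to polynomials, where it follows from Lemma~\ref{lem:free} by the method of moments.

(b) Apply (a) and monotone convergence to real and imaginary parts. This shows that bounds in $\|\cdot\|_r$, $2\le r\le\infty$, pass to the limit, up to a factor $2$. So $\sfb\in L^8$. Choose $P$ close to $\sfb$ in $L^2\cap L^8$. Then $\|B_N-P_N\|_4\le\|B_N-P_N\|_2^{1/3}\|B_N-P_N\|_8^{2/3}$ is small. Do the same for $B_N'$ and use H\"older's inequality.

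(c) We may assume $B_N=\Op(\chi)P_N$, as in the previous proof. Multiplying $\Op(b)$ on the left by $\one_{(0,\infty)}(x)$, or on the right by $\one_J(D)$, multiplies the symbol exactly. With \eqref{egorov} and adjoints, this gives the claim for $B_N=\Op(\chi)$. The factor $P_N$ is bounded in operator norm, so the claim follows by approximating the new symbol in $L^2$.

(d) We have $\Pi_\pm\Op(b)=\Op(\Pi_\pm b)$ exactly. So it suffices to treat $B_N=P_N$ with $E_\cB P=0$. Take a finite partition of $\R$ into intervals, with projections $E_j$. The operator $\Pi_+P_N$ differs from $\sum_{i>j}E_iP_NE_j$ by at most $\|\sum_jE_jP_NE_j\|_2$. By (c), this tends to $\|\sum_jE_jPE_j\|_2$. The latter is small for fine partitions, because the set $\{p_0=p_n\}$ has measure zero when $n\ge1$. The same argument applies in $\mathcal F$, and to $\Pi_-$.
\end{proof}

\begin{lemma}\label{lem:dyson}
Each $A_I^{(n)}$ converges to an element $\sa_I^{(n)}$ of the von Neumann algebra generated by $\cB$ and the $\sa_J$, $J\subset I$. Moreover,
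$$
\sa_I^{(2)}=\gamma_I+\big[\one_I(Y_{01})\one_I(Y_{12})\one(Y_{01}>Y_{12})\big]_2 .
$$
\end{lemma}

\begin{proof}
Divide $I$ into increasing dyadic intervals $I_j$ of length $\delta$. Then
$$
A_I^{(2)}=\sum_{i>j}A_{I_i}A_{I_j}+\sum_j\E A_{I_j}^{(2)}+\sum_j\big(A_{I_j}^{(2)}-\E A_{I_j}^{(2)}\big).
$$
Decouple the last sum as in \eqref{dec}. By \eqref{kappa}, its mean square in $\|\cdot\|_2$ is $O(\delta^{3/4})$. The second sum converges to $\gamma_I$. Letting $N\to\infty$ and then $\delta\to0$ gives the formula. For $n\ge3$,
\begin{equation}\label{chen}
A_I^{(n)}=\sum_jA_{I_j}^{(n)}+\sum_{m\ge2}\ \sum_{n_1+\dots+n_m=n}\ \sum_{j_1>\dots>j_m}A_{I_{j_1}}^{(n_1)}\cdots A_{I_{j_m}}^{(n_m)},
\end{equation}
with all $n_i\geq1$. The first sum is $O(\delta^{1/8})$ by Proposition~\ref{prop:rough}. The rest converges by induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
We work on the event of Proposition~\ref{prop:rough}. The operator $S$ is the ordered product, over the unit dyadic intervals $I$, of the series $\sum_n(i\lambda)^nA_I^{(n)}$. Hence $S=1+\sum_{n\ge1}\lambda^nS_n$ with $\tn{S_n}\le C^n$, and \eqref{H} holds for small $\lambda$. By Lemma~\ref{lem:dyson}, $S_n\to\sS_n$. We define
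$$
\sS=1+\sum_{n\geq1}\lambda^n\sS_n .
$$
The limit of \eqref{chen} determines $\sS$ from the $\sa_I$ and the $\gamma_I$. It is the time-ordered exponential associated with the free It\^o equation $d\sS=(i\lambda\,d\sa-\lambda^2d\gamma)\sS$, in which $Y$ plays the role of time.

By \eqref{LU}, $K_-=1+\sum\lambda^nB_n$, where
\begin{equation}\label{rec}
B_n=-\Pi_-\Big(S_n+\sum_{j=1}^{n-1}S_jB_{n-j}\Big),\qquad\|B_n\|_r\le C^n\quad(2\le r\le16).
\end{equation}
Similarly, $K_+^{-1}S=K_-^{-1}$ gives $K_+^{-1}-1=-\Pi_+(K_+^{-1}(S-1))$. So $\|K_+^{-1}-1\|_r\lesssim\lambda$ in the same range. It follows that $F=\sum\lambda^nF_n$, with
\begin{equation}\label{Fbound}
\|F_n\|_r\le C^n,\qquad\|F\|_r+\|(1+F)^{-1}-1\|_r\lesssim\lambda\qquad(2\le r\le8).
\end{equation}
By Lemma~\ref{lem:rules}, $B_n\to\sfb_n$ and $F_n\to\sff_n$, and the $\sfb_n$ obey the recursion \eqref{rec} in $\cM$. Set $\sk_-=1+\sum\lambda^n\sfb_n$ and $\sk_+=\sS\sk_-$. Then $\sk_\pm-1\in\Pi_\pm L^2(\cM)$, and
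$$
F\to\sff=\sum\lambda^n\sff_n=\sk_-^*\sk_--1=\sk_+^*\sk_+-1 .
$$

The function $\psi(s)=(1+s-(1+s)^{-1})^2$ and its fourth power are convex on $(-1,\infty)$ and vanish at $0$. By Jensen's trace inequality and \eqref{Fbound}, every orthogonal projection $P$ satisfies
\begin{equation}\label{psi}
\tr_N\psi(PFP)\lesssim\lambda^2,\qquad\tr_N\psi^4(PFP)\lesssim\lambda^8 .
\end{equation}
By Lemma~\ref{lem:rules}(a),(c), the same bounds hold for $\Omega\sff\Omega$.

Let $h_\delta$ equal $h$ on $[\delta-1,\infty)$, continued to the left by its second order Taylor polynomial. Then $|h|\lesssim\psi$ and $|h-h_\delta|\lesssim\delta\psi$. Put $\Phi_N(\tau,X,Y)=\frac{2\pi}N\Psi(N\tau,NX,NY)$. Apply Lemma~\ref{lem:rules}(a) to $h_\delta$ and use \eqref{psi}. We find that $\Phi_N$ is uniformly bounded and converges, at each point and in probability, to
$$
\Phi=\tr h(\Omega\sff\Omega).
$$
Finally, \eqref{hirota} reads $\mathcal E_N=\frac1{3\pi}(\Box-N^{-2}\partial_X^4)\Phi_N$. Dominated convergence completes the proof.
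\end{proof}

\section{Expansion of the energy density}\label{sec:exp}

The function $h$ differs from its Taylor polynomial of degree seven by $O(\psi^4)$. So \eqref{Fbound} and \eqref{psi} give
\begin{equation}\label{taylor}
\Phi=\lambda^2\Phi_2+\lambda^4\Phi_4+\lambda^6\Phi_6+O(\lambda^8),\qquad\text{uniformly in }(\tau,X,Y).
\end{equation}
Each $\Phi_j$ is a finite combination of traces of products of the elements $\Omega\sff_n\Omega$. Odd orders are absent by the symmetry $\sa\mapsto-\sa$.

Write $\Omega_i=\Omega(z_i)$ and $\delta_i=\delta(\zeta_i-\vartheta_{p_i})$. A direct computation gives
\begin{equation}\label{box}
\Box\Omega_i=0,\qquad\Box(\Omega_i\Omega_j)=-12(p_i-p_j)^2\delta_i\delta_j .
\end{equation}
For a product of three factors, one sums the second expression, multiplied by the remaining factor, over the three pairs.

\begin{proof}[Proof of Theorem~\ref{th2}(i)]
We use Wick's rule. A product of kernels is their concatenation, plus the terms in which adjacent edges are identified and integrated against $\sigma_0$. Let $\gamma=\gamma_{[-R,R]}$. Let $\gamma_<$ and $\gamma_>$ correspond to the parts of $[-R,R]$ below and above $Y_{01}$. By Lemma~\ref{lem:dyson} and \eqref{chen},
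$$
\sS_1=[i]_1,\qquad\sS_2=-[\one(Y_{01}>Y_{12})]_2-\gamma,
$$
and the component $n=1$ of $\sS_3$ is $-i(\gamma_>(z_0)+\gamma_<(z_1))$.

Put $\chi_{ij}=\one(p_i>p_j)$ and $\nu(z_0)=\int\sigma_{01}\chi_{01}\,dz_1$. The recursion \eqref{rec} gives
$$
\sfb_1=[-i\chi_{10}]_1,\qquad\sfb_2=\big[\chi_{20}\big(\one(Y_{01}>Y_{12})-\chi_{21}\big)\big]_2+d,\qquad d=\Pi_-(\gamma-\nu).
$$
With $t_*=t_*(z_0,z_1,z_2)$, we have $Y_{01}-Y_{12}=6(p_2-p_0)t_*$. Set
$$
c_{ijl}=\one\big((p_j-p_i)(p_j-p_l)t_*>0\big),\qquad\epsilon_{ij}=i\sgn(p_i-p_j),\qquad\varphi=\nu+2\re d .
$$
From $\sff_n=\sfb_n+\sfb_n^*+\sum_{j=1}^{n-1}\sfb_j^*\sfb_{n-j}$ we obtain
$$
\sff_1=[\epsilon_{01}]_1,\qquad\sff_2=[c_{012}\epsilon_{01}\epsilon_{12}]_2+\varphi .
$$
Write the component $n=1$ of $\sff_3$ as $\epsilon_{01}H(z_0,z_1)$. For $p_0<p_1$ it comes from $-\sS_3-\sS_2\sfb_1-\sS_1\sfb_2+\sfb_1^*\sfb_2+\sfb_2^*\sfb_1$. This gives
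\begin{align*}
H={}&\gamma_<(z_0)-\gamma_<(z_1)+\overline{d(z_0)}+d(z_1)+\int\sigma_{02}(\chi_{02}-\chi_{12})\one(Y_{02}<Y_{01})\,dz_2\\
&+\int\sigma_{12}\big(\chi_{12}\one(Y_{12}<Y_{01})+\chi_{02}\one(Y_{12}>Y_{01})\big)\,dz_2 .
\end{align*}
Now use $\re\gamma_I=\frac12\Gamma_I1$ and $\re d=\frac12(\varphi-\nu)$. Then $\re H=\frac12(\varphi(z_0)+\varphi(z_1))+M$, where $M$ is an integral in $z_2$ of $\sigma_{02}$ and $\sigma_{12}$, with the following coefficients:
$$
\begin{array}{c|ccc}
&p_2<p_0&p_0<p_2<p_1&p_1<p_2\\ \hline
t_*>0&(-\frac12,\frac12)&(0,0)&(\frac12,-\frac12)\\[2pt]
t_*<0&(0,0)&(-\frac12,-\frac12)&(0,0)
\end{array}
$$
In other words,
$$
M=\int c_{021}\Big[\big(c_{102}-\tfrac12\big)\sigma_{02}+\big(c_{012}-\tfrac12\big)\sigma_{12}\Big]dz_2 .
$$
This formula is symmetric in $z_0,z_1$, so it also holds for $p_0>p_1$.

We have $\Phi_2=-\frac12\iint\sigma_{01}\Omega_0\Omega_1$. By \eqref{box}, it produces the term of order $\lambda^2$ in \eqref{ekin}. Next,
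\begin{align*}
\Phi_4&=-\tfrac12\|\Omega\sff_2\Omega\|_2^2-\tr(\Omega\sff_1\Omega\sff_3)+\tr(\Omega\sff_1\Omega\sff_1\Omega\sff_2)-\tfrac14\tr(\Omega\sff_1)^4\\
&=-\frac12\int\Omega\varphi^2-\frac12\iiint\sigma_{01}\sigma_{12}\,\Omega_0\Omega_2\,(c_{012}-\Omega_1)^2-\iint\sigma_{01}\Omega_0\Omega_1M .
\end{align*}
By \eqref{box}, $\Box\Phi_4=6\iint(p_0-p_1)^2\delta_0\delta_1\Sigma\,dz_0dz_1$, where
$$
\Sigma=\int\Big\{\sigma_{02}\sigma_{21}(c_{021}-\Omega_2)^2+\sigma_{01}(c_{021}-\Omega_2)\big[(2c_{012}-1)\sigma_{12}+(2c_{102}-1)\sigma_{02}\big]\Big\}\,dz_2 .
$$
On the support of $\delta_0\delta_1$ and for $\tau>0$, \eqref{line} gives
$$
c_{021}-\Omega_2=\sgn\big((p_2-p_0)(p_2-p_1)\big)\one_{0<t_*<\tau}.
$$
Substituting, we find that $\Sigma$ is exactly the coefficient $\sigma^{(2)}$ obtained from \eqref{mild}. Now (i) follows from \eqref{ekin} and \eqref{taylor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}(ii)]
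\emph{Step 1: the data.} For $i=1,\dots,4$, set $\bar p_i=i-1$ and $\bar z_i=(\bar p_i^3,\bar p_i)$. Cut $\R$ at $\frac12,\frac32,\frac52$ into four intervals $J_i\ni\bar p_i$, and let $E_i=\one_{J_i}(p)\in\cB$.

We take three packets in \eqref{data}, one for each of the pairs $(1,2)$, $(1,3)$, $(2,4)$. The packet $(i,j)$ has small support around the position $(X,Y)(0;\bar z_i,\bar z_j)$ and the wave vectors $\pm k(\bar p_i,\bar p_j)$, and does not vanish there. The three positions are $(0,-\frac12)$, $(0,-2)$ and $(-12,-\frac{13}2)$. Thus $\sigma_0$ couples only $J_1$ with $J_2$, at ordinates $Y>-1$, and $J_1$ with $J_3$ and $J_2$ with $J_4$, at ordinates $Y<-1$.

Choose $g\ge0$ with $g(1,72,30)>0$, supported close to this point. There $\vartheta_p=12(p-2)(p-3)$. So on the support of $g$, the polynomial $\vartheta_p$ has two roots $q_*$ and $p_*$, in the interiors of $J_3$ and $J_4$ respectively.

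\emph{Step 2: we have $E_4\sff E_3=0$.} Write $\sS=\sS'\sS''$, where $\sS'$ comes from $Y>-1$ and $\sS''$ from $Y<-1$. By Lemma~\ref{lem:dyson}, $\sS'$ commutes with $E_1+E_2$ and with $E_4$, while $\sS''$ commutes with $E_2+E_4$.

Let $\mathsf v=\sk_-E_3$. Triangularity gives $E_4\mathsf v=0$ and $(E_1+E_2)\sS\mathsf v=(E_1+E_2)\sk_+E_3=0$. Since $\sS'$ is unitary, it follows that
$$
0=E_2\sS''\mathsf v=E_2\sS''E_2\mathsf v .
$$
As $\|\sS''-1\|<1$ for small $\lambda$, this forces $E_2\mathsf v=0$. Hence
$$
E_4\sk_+E_3=\sS'E_4\sS''(E_2+E_4)\mathsf v=0 .
$$
Finally $\sk_+E_4=E_4\sk_+E_4$, so $E_4\sff E_3=E_4\sk_+^*E_4\sk_+E_3=0$.

\emph{Step 3: the true outgoing energy.} By scaling,
$$
\langle e_\lambda,g_T\rangle=\frac1{3\pi}\int\Phi(T\tau,TX,TY)\,\Box g .
$$
On the support of $g$, the projection $\Omega(T\tau,TX,TY)$ converges almost everywhere in $(\zeta,p)$ to $E=\one_{(q_*,p_*)}(p)$. So $\Omega\sff\Omega\to E\sff E$ in $L^2\cap L^8$. By \eqref{lip}, \eqref{psi} and the approximation of $h$ by $h_\delta$, the function $\Phi(T\cdot)$ converges boundedly to $\tr h(E\sff E)$.

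By Step 2, $E\sff E$ is block diagonal with respect to $E_3$ and $E_4$. Therefore
$$
\tr h(E\sff E)=\phi_3(q_*)+\phi_4(p_*)
$$
with bounded functions $\phi_3,\phi_4$. Locally, a smooth function of $p_*$ is a constant plus a superposition of the functions $\one(p<p_*)=\one(\vartheta_p<0)$. These are annihilated by $\Box$. By approximation $\Box\phi_4(p_*)=0$, and likewise $\Box\phi_3(q_*)=0$. Hence $\langle e_\lambda,g_T\rangle\to0$ for all small $\lambda$.

The coefficients $\Phi_j(T\cdot)$ also converge boundedly, and the remainder in \eqref{taylor} is uniform. So the coefficient of $\lambda^6$ in $\langle e_\lambda,g_T\rangle$ tends to $0$ as $T\to\infty$.

\emph{Step 4: the predicted outgoing energy.} By \eqref{ekin},
$$
\langle e^{\rm kin}_\lambda,g_T\rangle=\frac1\pi\int_0^\infty\!\!\iint|p-q|\,\sigma(T\tau;z,z')\,g\big(\tau,T^{-1}(X,Y)(T\tau;z,z')\big)\,dz\,dz'\,d\tau .
$$
This is a power series in $\lambda^2$, uniformly convergent for $T\ge1$. As $T\to\infty$, its coefficient of $\lambda^6$ tends to
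$$
c_0=\frac1\pi\iint|p-q|\,\sigma^{(3)}(\infty;z,z')\int_0^\infty g\big(\tau,12pq\tau,6(p+q)\tau\big)\,d\tau\,dz\,dz' .
$$
Only pairs with $p\in J_3$ and $q\in J_4$, or conversely, contribute.

For such pairs $\sigma^{(1)}=\sigma^{(2)}=0$, since no interval is coupled to both $J_3$ and $J_4$. So only the first term of the bracket in \eqref{mild} contributes to $\sigma^{(3)}$. It involves $\sigma^{(2)}$ on $J_3\times J_2$ and on $J_1\times J_4$. There $\sigma_0=0$, and so $\sigma^{(2)}\ge0$. Consequently, for $p\in J_3$ and $q\in J_4$,
$$
\sigma^{(3)}(\infty;z,z')\ge\iint\one\big(0<t_*(z,z_1,z_2)<t_*(z,z_2,z')\big)\,\sigma_0(z,z_1)\sigma_0(z_1,z_2)\sigma_0(z_2,z')\,dz_1dz_2 .
$$
We have $t_*(\bar z_3,\bar z_1,\bar z_2)=\frac14$ and $t_*(\bar z_3,\bar z_2,\bar z_4)=\frac12$. The right-hand side is therefore positive near $(\bar z_3,\bar z_4)$, and $c_0>0$.

By part (i), the terms of order $\lambda^2$ and $\lambda^4$ in $\langle e_\lambda^{\rm kin}-e_\lambda,g_T\rangle$ cancel. Steps 3 and 4 then give
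$$
\langle e_\lambda^{\rm kin}-e_\lambda,g_T\rangle=(c_0+o_{T\to\infty}(1))\lambda^6+O(\lambda^8),
$$
where the $o(1)$ does not depend on $\lambda$ and the last term is uniform in $T\ge1$. This completes the proof of Theorem~\ref{th2}.
\end{proof}

\begin{remark}
The first part of Step 3 applies to all data \eqref{data}. It shows that the distribution of the outgoing energy over velocities is determined by the single function $(q,p)\mapsto\tr h(\one_{(q,p)}\sff\one_{(q,p)})$, that is, by the regularized principal minors of $1+\sff$ on intervals.
\end{remark}

\end{document}
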